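\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Rp}{\mathcal R^+}
\newcommand{\KO}{\mathit{KO}}
\newcommand{\RO}{\mathit{RO}}
\newcommand{\fs}{\mathfrak s}

\title{Positive Scalar Curvature on the Four-Sphere and Real Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the space of positive scalar curvature metrics on $S^4$ has non-zero homotopy groups in asymptotically at least half of all degrees. For connected sums of copies of $\CP^2$, or of $S^2\times S^2$, infinitely many homotopy groups are non-zero. The main input is a congruence for the real Seiberg-Witten degree of an involution that preserves a positive scalar curvature metric up to finitely many homotopies.
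\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Hitchin \cite{Hit74} used the Dirac operator to find non-trivial topology in the space
\[
\Rp(X)
\]
of positive scalar curvature metrics on a closed manifold $X$, with the $C^\infty$ topology. For a sphere of dimension at least six, this space is now known to have non-zero homotopy groups in at least four out of every eight degrees \cite{BERW17}; see also \cite{CSS18}. For the $3$-sphere it is contractible \cite{BK19}. The methods behind these results do not apply in dimension four.

In this paper we show that the $4$-sphere, always with its standard smooth structure, behaves like the spheres of high dimension. Put
\[
\phi(k)=\#\{\,0<s\le k : s\equiv 0,1,2,4 \bmod 8\,\}.
\]
We prove in Theorem~\ref{thm:sphere} that, for every $k\geq 1$,
\[
\#\{\,1\le j<k : \pi_j(\Rp(S^4),g_{\mathrm{round}})\neq 0\,\}\ \ge\ \phi(k)-2 .
\]
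So the non-zero groups have lower density at least $1/2$. In Theorem~\ref{thm:general} we prove that each of
\[
\Rp(\#_n\CP^2),\qquad \Rp(\#_n(S^2\times S^2))
\]
has infinitely many non-zero homotopy groups. The same holds for the spaces of positive Ricci curvature metrics on $S^4$, $\CP^2$ and $S^2\times S^2$, and for the spaces of positive sectional curvature metrics on $S^4$ and $\CP^2$. The proofs bound the number of non-zero groups from below. They do not identify the individual degrees, nor decide whether the classes have finite order.

Although no symmetry appears in these statements, they are proved using involutions. A \emph{real spin\textsuperscript{c} structure} in the sense of Li \cite{Li22} is an anti-linear lift of an involution $\iota$ of $X$ to the spinor bundle. It makes the Seiberg-Witten map equivariant. On the fixed part, in favourable cases, this map has a degree $|\deg(X,\iota)|$, introduced by Miyazawa \cite{Miy23}. The degree is $1$ when $\iota$ preserves a metric of positive scalar curvature. We weaken this hypothesis to the existence of a map
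\[
s:S^k\to \Rp(X),\qquad s(-z)=\iota_*s(z).
\]
None of the metrics $s(z)$ need be invariant, so the real equations need not make sense for any of them. Nevertheless we show, for $X=S^4$ say, that
\begin{equation}\label{eq:intro}
|\deg(X,\iota)|\equiv\pm1 \pmod{2^{\phi(k)+1}} .
\end{equation}
We then take an involution of $S^4$ of degree $3$ and try to construct $s$ one dimension at a time. Each obstruction can be removed by taking the connected sum of the involution with itself. This squares the degree, which gains only one power of $2$ in \eqref{eq:intro}. There must therefore be many obstructions.

Seiberg-Witten theory was first applied to $\Rp(X)$ by Ruberman \cite{Rub01}, who found simply connected $4$-manifolds for which it is disconnected. Higher-dimensional families were studied by Konno \cite{Kon19} and by Auckly and Ruberman \cite{AR25}. In those works the second Betti number grows with the dimension of the family. Watanabe's rational classes of disc bundles do not help, since they carry fibrewise positive scalar curvature \cite{BW23}. To our knowledge, there was no closed $4$-manifold for which $\Rp$ was known to have infinitely many non-zero homotopy groups, and it was not known whether $\Rp(\CP^2)$ is contractible.

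The closest earlier work is that of Kang, Park and Taniguchi \cite{KPT26}. They express an invariant of the mapping torus of a covering involution through Miyazawa's degree. From this they obtain an exotic diffeomorphism of $S^4$, with applications to positive scalar curvature. The idea that the degree is visible to a families invariant is theirs; see also \cite{KPT24} for families over classifying spaces. A mapping torus is a family over $\RP^1$, whereas we work over every $\RP^k$. They also found involutions of the standard $S^4$ with non-trivial degree, using Cappell-Shaneson $2$-knots. We give a different example, and do not use their results.

Real Seiberg-Witten theory goes back to Tian and Wang \cite{TW09}, and its stable homotopy version was developed by Konno, Miyazawa and Taniguchi \cite{KMT24}. Bounding fixed-point degrees by the $K$-theory of projective spaces is a classical method, due to Landweber \cite{Lan69}. The product we use on $\Rp(S^4)$ is a version of the one constructed by Walsh \cite{Wal14}.

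\subsection{Sectional Guide}
Section~\ref{sec:model} proves the congruence for maps between finite dimensional representations. Section~\ref{sec:top} constructs the involutions. Section~\ref{sec:gauge} recalls the degree and states the results about it that we quote. We prove \eqref{eq:intro} in Section~\ref{sec:families}, and compute the degree of our involution of $S^4$ in Section~\ref{sec:gluing}. Section~\ref{sec:doubling} contains the obstruction theory. The main theorems are deduced in Section~\ref{sec:main}, and Section~\ref{sec:examples} lists special cases.

\section{Finite Dimensional Model}\label{sec:model}
Let $\Gamma=\Z/2$, acting antipodally on $S^k$. We write $L$ both for the sign representation and for the associated line bundle over $\RP^k$. Let
\[
\chi:\RO(\Gamma)\to\Z
\]
be the character at the generator, so $\chi(L)=-1$. By \cite[Theorem~7.4]{Ada62}, the ring $\KO(\RP^k)$ is the quotient of $\RO(\Gamma)$ by the multiples of $2^{\phi(k)}(1-L)$. Hence $\chi$ descends to a ring homomorphism
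\begin{equation}\label{eq:chi}
\KO(\RP^k)\to \Z/2^{\phi(k)+1}.
\end{equation}

Let $V$ be an orthogonal representation of $\Gamma$, with unit disc $D(V)$ and unit sphere $S(V)$. Let $W=V\oplus L^{\oplus b}$ and $c=\lceil b/8\rceil$. Consider an equivariant map
\[
f:(D(V),S(V))\to (W,W\setminus 0).
\]
Since $V^\Gamma=W^\Gamma$, the restriction of $f$ to the fixed subspaces has a degree $\delta\in\Z$.

\begin{prop}\label{prop:model}
Let $k\ge1$. Suppose that the map $(z,v)\mapsto f(v)$ on $S^k\times D(V)$ is equivariantly homotopic, through maps with no zero on $S^k\times S(V)$, to a family of injective linear maps $l_z:V\to W$. Suppose that the cokernels form a bundle over $\RP^k$ isomorphic to $L^{\oplus b}$. Then
\[
16^c\,\delta\equiv\pm16^c \pmod{2^{\phi(k)+1}}.
\]
\end{prop}

\begin{proof}
We may take the product of $f$ with the identity of a representation, and we may add copies of $L$ to $W$. So assume that $V=\R^{8p}\oplus L^{\oplus 8q}$ with $p\geq 1$, and that $b=8c$.

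The element $-1\in SO(8)$ lifts to the volume element of $\mathrm{Spin}(8)$. This has order two, and acts by $+1$ and $-1$ on the two real half-spin representations. Thus $L^{\oplus 8}$ is a spin representation, with Euler class
\[
e=8(1-L),\qquad \chi(e)=16 .
\]
By the equivariant Thom isomorphism \cite{Ati68}, there are Thom classes $U_V,U_W$ in $\KO_\Gamma$ and a unique $\alpha\in\RO(\Gamma)$ with $f^*U_W=\alpha\,U_V$. Restricting this identity to $V^\Gamma$ gives $\alpha e^q=\delta e^{q+c}$. Therefore
\[
\chi(\alpha)=16^c\,\delta .
\]

Now pass to the associated bundles $\mathbf V,\mathbf W$ over $\RP^k$. By hypothesis $l^*U_{\mathbf W}=\alpha\,U_{\mathbf V}$, and $l$ extends to an isomorphism $\mathbf V\oplus L^{\oplus 8c}\cong\mathbf W$. Under this isomorphism, $U_{\mathbf W}$ and $U_{\mathbf V}\,U_{L^{\oplus 8c}}$ are the Thom classes of two choices of orientation and spin structure on one bundle. They therefore differ by a sign and a real line bundle. So the image of $\alpha$ in $\KO(\RP^k)$ is $\pm e^c$ or $\pm Le^c$. Apply \eqref{eq:chi}.
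\end{proof}

\section{Topological Setup}\label{sec:top}
All involutions are smooth, orientation-preserving, and different from the identity.

\subsection{Real structures}
\hfill\break
Let $\iota$ be an isometric involution of an oriented Riemannian $4$-manifold $X$. A \emph{real spin\textsuperscript{c} structure} $(\fs,\tau)$ is a spin\textsuperscript{c} structure $\fs$ together with an anti-linear isometric involution $\tau$ of the spinor bundles $S^\pm$ which covers $\iota$ and satisfies
\[
\tau(\xi\cdot\Phi)=(\iota_*\xi)\cdot\tau(\Phi)
\]
for tangent vectors $\xi$ \cite[Section~3.3]{Li22}. Suppose that $\iota$ preserves a spin structure and that its lifts square to $-1$. We then say that $\iota$ has \emph{odd type}. The condition on the lifts is automatic if $X$ is connected and $\iota$ fixes a surface. Composing a lift with multiplication by the quaternion $j$ gives a real structure \cite[Section~3.2]{Li22}.

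Let $b^1_-$ and $b^+_-$ be the dimensions of the $(-1)$-eigenspaces of $\iota^*$ on $H^1(X;\R)$ and on $H^+(X;\R)$.

\begin{defn}
A closed connected $(X,\iota,\fs,\tau)$ is \emph{balanced} if $b^1_-=b^+_-=0$ and $c_1(\fs)^2=\sigma(X)$.
\end{defn}

\begin{exmp}\label{ex:standard}
The following are balanced, fix a surface, and have an invariant metric of positive scalar curvature.
\begin{itemize}[leftmargin=*]
\item $S^4=\R^4\cup\{\infty\}$, with $\varrho=\mathrm{diag}(1,1,-1,-1)$ and the spin structure.
\item $\overline{\CP}{}^2$, with complex conjugation and $c_1(\fs)$ a generator. For the existence of $\tau$, see \cite[Section~2]{Bar25}.
\item $S^2\times S^2$, with the exchange of the factors and the spin structure. Here $H^+$ is spanned by the invariant class of the diagonal.
\end{itemize}
These properties persist under equivariant connected sums at fixed points, since the Gromov-Lawson construction \cite{GL80} is equivariant there. We call the resulting involutions of $\#_n\overline{\CP}{}^2$ and $\#_n(S^2\times S^2)$ \emph{standard}.
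\end{exmp}

\subsection{Twins}
\hfill\break
The torus $T^2$ acts on $S^4\subset\mathbb C^2\oplus\R$ with a disc as orbit space. Let $P$ be the preimage of a collar of the boundary of this disc. It is a neighbourhood of the two spheres
\[
A=\{z_1=0\},\qquad B=\{z_2=0\},
\]
and its complement is $T^2\times D^2$. The orbits $e_1,e_2\subset\partial P=T^3$ of the circles rotating $z_1,z_2$ are meridians of $A$ and $B$.

Let $E$ be the exterior of a knot in $S^3$, with meridian $\mu$ and longitude $\lambda$. Put $Q=S^1\times E$, and let $t$ be the class of the circle factor. If $a,b$ are part of a basis of $H_1(\partial Q)$, define
\[
\Sigma(a,b)=P\cup Q
\]
by a linear gluing map with $e_1\mapsto a$ and $e_2\mapsto b$. The image of a third basis vector $e_3$ does not matter. Indeed, the shears $e_3\mapsto e_3+e_i$ extend over $P$ by means of the torus action and the projection of the collar to $S^1$, and $e_3\mapsto -e_3$ extends by reflecting the $\R$-coordinate. These extensions commute with $T^2$.

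We recall two standard facts \cite{Lit79,Plo84}.
\begin{itemize}[leftmargin=*]
\item $\Sigma(\mu,t+\lambda)$ is $S^4$, and $A$ is the $(\pm1)$-roll spin of the knot. A deform-spun knot and its axis sphere have a neighbourhood $P$, whose complement is the mapping torus of the deformation on $E$. The roll is isotopic to the identity by an isotopy that moves $\partial E$ once along $\lambda$. This identifies the mapping torus with $Q$, and the meridian of the axis with $t+\lambda$.
\item The Gluck twist of $\Sigma(a,b)$ along $A$ is $\Sigma(a+b,b)$. The twist rotates $A$ once along $e_2$ as one goes around $e_1$, so the new meridian of $A$ is $e_1+e_2$.
\end{itemize}

\subsection{An involution of the four-sphere}\label{subsec:involution}
\hfill\break
From now on, $E$ is the double cover of a solid torus branched along the closed $3$-braid $\beta=\sigma_1\sigma_2^{-1}$, and $\kappa$ is the covering involution. The closure of $\beta$ in $S^3$ is the unknot, so $E$ is the exterior of a knot in $S^3$, the lift of the braid axis. This knot is fibred of genus one, with monodromy of trace $3$. It is the figure-eight knot.

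The curve $\mu$ projects bijectively to a meridian of the axis, and $\lambda$ doubly covers a longitude. So $\kappa$ acts on $\partial E$ as translation by $\lambda/2$.

Let $Y$ be the filling of $E$ along $\mu+\lambda$. Then $\kappa$ extends over the new solid torus as a free rotation. In the quotient, this filling adds two full twists to $\beta$, and we orient $\lambda$ so that they are positive. The resulting braid $(\sigma_1\sigma_2)^6\beta$ is conjugate to $(\sigma_1\sigma_2)^5\sigma_1^2$, whose closure is the $(-2,3,7)$-pretzel knot. Thus $(Y,\kappa)$ is the double branched cover of that knot.

Consider the two closed manifolds
\[
M=S^1\times Y=(T^2\times D^2)\cup Q,\qquad
\Sigma=\Sigma(t+\lambda+\mu,\ t+\lambda)=P\cup Q .
\]
On $M$ we have the free involution $(w,y)\mapsto(-w,\kappa y)$. It acts on $\partial Q$ as translation by $(t+\lambda)/2$. Its restriction to $Q$ therefore extends over $P$ by $z_2\mapsto -z_2$. We obtain an involution $\iota_\Sigma$ of $\Sigma$ whose fixed set is the sphere $B$.

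\begin{lem}\label{lem:standard}
The manifold $\Sigma$ is diffeomorphic to $S^4$.
\end{lem}

\begin{proof}
By the two facts above, $\Sigma$ is the Gluck twist of $S^4$ along a roll spin of the figure-eight knot. Naylor and Schwartz \cite{NS22} prove that the Gluck twist along the $m$-twist $n$-roll spin of any knot of unknotting number one is diffeomorphic to $S^4$, for all integers $m,n$.
\end{proof}

\begin{lem}\label{lem:spin}
The restriction to $Q$ of the spin structure of $\Sigma$ extends over $M$. The involution of $M$ has odd type for this extension.
\end{lem}

\begin{proof}
Compare a spin structure on $T^3$ with the one given by the invariant framing. The difference is a homomorphism $\varepsilon:H_1(T^3)\to\Z/2$. The spin structure extends over a filling by $T^2\times D^2$ exactly when $\varepsilon$ is $1$ on the filled slope.

For the spin structure of $\Sigma$ we have
\[
\varepsilon(t+\lambda+\mu)=\varepsilon(t+\lambda)=\varepsilon(\lambda)=1,
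\]
because the first two curves bound normal discs of $A$ and $B$, and the third bounds a Seifert surface. Hence $\varepsilon(\mu)=0$ and $\varepsilon(\mu+\lambda)=1$, which gives the extension. It is unique, since $H_1(Q)\to H_1(M)$ is onto, and so it is preserved by the involution. A lift squares to $-1$ over $Q$, because $\iota_\Sigma$ fixes a surface. It therefore does so over all of $M$.
\end{proof}

\section{Gauge Theory Setup}\label{sec:gauge}

\subsection{The Seiberg-Witten map}
\hfill\break
Let $X$ be closed, with a spin\textsuperscript{c} structure $\fs$ and a metric $g$. Let $A_g$ be a connection on the determinant line with $F^+_{A_g}=0$. We regard
\[
\mathcal A=L^2_3(iT^*X\oplus S^+),\qquad
\mathcal B=L^2_2(i\Lambda^+\oplus S^-)\oplus \bigl(L^2_2(X;i\R)/i\R\bigr)
\]
as real Hilbert spaces. The Seiberg-Witten map is
\[
\mathfrak F_g:\mathcal A\to\mathcal B,\qquad
(a,\Phi)\mapsto\bigl(d^+a-q(\Phi),\ D_{A_g}\Phi+a\cdot\Phi,\ d^*a\bigr),
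\]
where $q(\Phi)$ is the self-dual form corresponding to $(\Phi\Phi^*)_0$. Its zeros are the solutions of the unperturbed equations in Coulomb gauge. We write
\[
\mathfrak F_g=l_g+n_g,
\]
with $l_g$ linear and Fredholm, and $n_g$ compact and homogeneous of degree two.

\subsection{The degree}
\hfill\break
Suppose that $(X,\iota,\fs,\tau)$ is balanced. Take $g$ invariant and $A_g$ real, which is possible as $b^+_-=0$. Let $\Gamma$ act by $\tau$ on spinors and by $-\iota^*$ on imaginary-valued forms. Then $\mathfrak F_g$ is equivariant, and restricts to
\[
\mathfrak F_g^\Gamma:\mathcal A^\Gamma\to\mathcal B^\Gamma .
\]
This map has a bounded zero set, and index zero by \cite[Section~4.3]{Li22}. The absolute value of the degree of a finite dimensional approximation is an invariant $|\deg(X,\iota)|$ \cite{Miy23,Bar25}. We omit $(\fs,\tau)$ from the notation.

If $g$ has positive scalar curvature, the Weitzenb\"ock formula shows that the origin is the only zero of $\mathfrak F_g^\Gamma$ and that it is non-degenerate. In that case $|\deg(X,\iota)|=1$. We quote two further facts here, and a gluing theorem in Section~\ref{sec:gluing}.

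\begin{thm}[{\cite[Section~1.2]{Bar25}; for $2$-knots, \cite{Miy23}}]\label{thm:sum}
For balanced manifolds, $|\deg|$ is multiplicative under equivariant connected sums at fixed points.
\end{thm}

\begin{thm}[\cite{Miy23,MPT25}]\label{thm:three}
The manifold $M$ of Subsection~\ref{subsec:involution} has a unique real spin\textsuperscript{c} structure. For a suitable orientation, its degree is $3$.
\end{thm}

\begin{proof}
The quotient of $M$ is the mapping torus of $\kappa$. By \cite{Zee65}, this is the result of surgery on the $2$-twist spin of the $(-2,3,7)$-pretzel knot. Miyazawa shows in \cite[Section~4]{Miy23} that this $2$-knot has degree $3$. By \cite[Lemma~7.1 and Proposition~7.3]{MPT25}, the double cover of the surgery on a $2$-knot has a unique real spin\textsuperscript{c} structure, and its degree is that of the $2$-knot.
\end{proof}

We give $M$ this orientation, and orient $\Sigma$ so that the two orientations agree on $Q$.

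\section{Families of Metrics}\label{sec:families}

\begin{defn}
An \emph{equivariant $k$-sphere} in a $\Gamma$-space $Z$ is an equivariant continuous map $S^k\to Z$.
\end{defn}

An involution of $X$ makes $\Rp(X)$ a $\Gamma$-space. An equivariant $k$-sphere in $\Rp(X)$ is the same as a fibrewise metric of positive scalar curvature on the bundle $S^k\times_\Gamma X\to\RP^k$.

\begin{thm}\label{thm:congruence}
Let $(X,\iota,\fs,\tau)$ be balanced, with $b_1(X)=0$. Assume that $b^+(X)=0$ or that $c_1(\fs)$ is torsion, and put $c=\lceil b^+(X)/8\rceil$. If $\Rp(X)$ contains an equivariant $k$-sphere, $k\geq 1$, then
\[
16^c\,|\deg(X,\iota)|\equiv\pm16^c\pmod{2^{\phi(k)+1}} .
\]
\end{thm}

\begin{proof}
\emph{Step 1: the family.}
Fix an invariant metric $g_*$ and a real connection $A_*$ on the determinant line, and use them to define $\mathcal A$ and $\mathcal B$. For any metric $g$, the positive square root of $g_*^{-1}g$ identifies the orthonormal frames of $g$ with those of $g_*$. This identifies their spinors and self-dual forms. Since $b_1(X)=0$, there is a unique connection $A_g$ with $g$-harmonic curvature such that $A_g-A_*$ is $g$-coclosed. Our assumption gives $F^+_{A_g}=0$.

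We obtain maps $\mathfrak F_g:\mathcal A\to\mathcal B$ depending continuously on $g$. The construction is natural, so the generator $\gamma$ of $\Gamma$ satisfies
\[
\mathfrak F_{\iota_*g}(\gamma x)=\gamma\,\mathfrak F_g(x).
\]
Let $s$ be the given sphere. Extend it equivariantly over the ball $D^{k+1}$ by sending $rz$ to the metric $(1-r)g_*+r\,s(z)$. We write $\mathfrak F_y=l_y+n_y$ for the map at $y\in D^{k+1}$. By the compactness theorem for the Seiberg-Witten equations \cite{BF04}, there is an $R>0$ such that all zeros of all $\mathfrak F_y$ have norm less than $R$.

\emph{Step 2: the boundary.}
Let $z\in S^k$, so that the metric has positive scalar curvature. By the Weitzenb\"ock formula a zero of $\mathfrak F_z$ has $\Phi=0$, and then $a=0$ because $b_1(X)=0$. The same formula shows that the Dirac operator is injective. It has index zero, so it is bijective. Thus $l_z$ is injective, and its cokernel is the space $iH^+_z$ of harmonic self-dual forms. For $0<\theta\le1$ we have
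\[
l_zx+\theta\, n_z(x)=\theta^{-1}\mathfrak F_z(\theta x).
\]
Hence $l_z+\theta n_z$ vanishes only at the origin, for every $\theta\in[0,1]$.

\emph{Step 3: finite dimensional approximation.}
Let
\[
C=(D^{k+1}\times\{1\})\cup(S^k\times[0,1]).
\]
The map $(y,\theta,x)\mapsto l_yx+\theta n_y(x)$ is proper on $C\times\{\|x\|=R\}$, being a compact perturbation of a compact family of Fredholm operators. It has no zero there, so its norm is at least $2\eta$ for some $\eta>0$. Choose a finite dimensional invariant subspace $W\subset\mathcal B$ such that
\begin{itemize}[leftmargin=*]
\item $W+\operatorname{im}l_y=\mathcal B$ for all $y\in D^{k+1}$, and
\item $n_y(x)$ lies within $\eta$ of $W$ for all $y\in D^{k+1}$ and $\|x\|\le R$.
\end{itemize}
Let $\Pi$ be the orthogonal projection to $W$. The spaces $V_y=l_y^{-1}(W)$ form a $\Gamma$-vector bundle over $D^{k+1}$, and for $(y,\theta)\in C$ the map
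\[
F_{y,\theta}=l_y+\theta\,\Pi n_y:V_y\to W
\]
has no zero of norm $R$. Since $D^{k+1}$ is equivariantly contractible, we can identify all $V_y$ with $V=V_0$, isometrically and equivariantly.

\emph{Step 4: reduction to the model.}
The virtual representation $V-W$ is the equivariant index of $l_0$. A complex vector space with an anti-linear involution is a multiple of $1+L$, so the Dirac operator, having index zero, contributes nothing. Since $b^+_-=0$, the generator acts by $-1$ on $iH^+$. Thus $W\cong V\oplus L^{\oplus b}$ with $b=b^+(X)$.

Put $f=F_{0,1}$. On the fixed subspaces, $f$ is a finite dimensional approximation of $\mathfrak F_{g_*}^\Gamma$, so its degree there is $\pm|\deg(X,\iota)|$. The maps $F_{rz,1}$ for $0\le r\le1$, followed by $F_{z,\theta}$ for $1\ge\theta\ge0$, form an equivariant homotopy from $f$ to the injections $l_z:V\to W$. The cokernels $iH^+_z$ extend to a $\Gamma$-bundle over $D^{k+1}$ with central fibre $L^{\oplus b}$. They therefore form the bundle $L^{\oplus b}$ over $\RP^k$, and Proposition~\ref{prop:model} applies.
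\end{proof}

\section{Gluing}\label{sec:gluing}
Let $T^3$ carry a translation of order two and a spin structure for which it has odd type. Its real Floer homotopy type is a sphere \cite[Proposition~4.24]{Miy23}. The reason is that, for a flat metric, the spin connection is the only real solution and has no harmonic spinors.

Consider compact connected spin $4$-manifolds $Z$ with this boundary, carrying an involution of odd type that extends the translation and acts trivially on $H^*(Z;\R)$. The relative real Bauer-Furuta invariant of such a $Z$ is a stable map between spheres. Let $d(Z)$ be the absolute value of its degree, or zero if the two spheres have different dimensions. Miyazawa's gluing theorem expresses the invariant of a union as the product of the relative invariants. It takes the following form here.

\begin{thm}[{\cite[Section~2.3 and Corollary~2.14]{Miy23}}]\label{thm:gluing}
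If two such manifolds $Z,Z'$ are glued equivariantly, preserving the spin structure of the boundary, and the union is balanced, then
\[
|\deg(Z\cup Z')|=d(Z)\,d(Z').
\]
\end{thm}

\begin{prop}\label{prop:three}
We have $|\deg(\Sigma,\iota_\Sigma)|=3$.
\end{prop}

\begin{proof}
Write $N=T^2\times D^2\subset M$. The involutions act trivially on the real cohomology of $P$, $Q$ and $N$. By Lemma~\ref{lem:spin}, the manifolds $\Sigma$ and $M$ induce the same structure on $Q$. Theorems~\ref{thm:three} and~\ref{thm:gluing} give
\[
|\deg(\Sigma,\iota_\Sigma)|=d(P)\,d(Q),\qquad 3=d(N)\,d(Q).
\]
The double of $N$ is $T^2\times S^2$. It is balanced and has an invariant metric of positive scalar curvature. So $d(N)\,d(-N)=1$, and $d(N)=1$.

In the same way, the linear involution of $S^4=P\cup(T^2\times D^2)$ shows that $d(P)=1$ for the spin structure that $P$ inherits from $S^4$, with either orientation. There are two spin structures on $P$, distinguished by $\varepsilon(e_3)$. As $\varepsilon(e_1)=1$, the equivariant shear $e_3\mapsto e_3+e_1$ exchanges them. So $d(P)=1$ for both.
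\end{proof}

\section{Doubling}\label{sec:doubling}

\subsection{Two $H$-spaces}
\hfill\break
Let $\mathcal D$ be the group of diffeomorphisms of $\R^4$ that are the identity on $\{|x|\ge1\}$. Let $\mathcal P$ be the space of positive scalar curvature metrics on $\R^4$ that equal the cylindrical metric $|x|^{-2}dx^2$ on $\{|x|\ge1\}$.

A metric $u^2dx^2$ has scalar curvature $-6u^{-3}\Delta u$, where $\Delta=\sum\partial_i^2$. So positivity is the convex condition $\Delta u<0$.

Fix a torpedo metric on the unit ball. This is an $O(4)$-invariant metric of positive scalar curvature which is round near the centre and cylindrical near the boundary \cite{EF21}. We write it in the form $u_{\mathrm{tor}}^2dx^2$, and regard it as a point $g_{\mathrm{tor}}\in\mathcal P$. Replacing the cylindrical end by the image of the torpedo under inversion defines a map
\begin{equation}\label{eq:cap}
\mathcal P\to\Rp(S^4).
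\end{equation}
Chernysh's theorem \cite{Che04,EF21} states that, in dimension at least three, the inclusion of the metrics that equal a given torpedo on a given disc is a weak homotopy equivalence. So \eqref{eq:cap} is one. It sends $g_{\mathrm{tor}}$ to a metric conformal to the round one, and hence into the component of the round metric.

\begin{lem}\label{lem:pants}
There are disjoint closed balls $B_\pm$ of equal radius $r$, centred at points $\pm p$ of the $x_1$-axis, and a positive $\varrho$-invariant smooth function $u$ on $\R^4\setminus\{\pm p\}$, such that
\[
\Delta u<0,\qquad u=|x|^{-1}\text{ on }\{|x|\ge1\},\qquad u=|x\mp p|^{-1}\text{ on }B_\pm .
\]
The balls can be taken inside any given neighbourhood of the origin.
\end{lem}

\begin{proof}
Let $p_1=(1,0,0,0)$, and start with
\[
v=\tfrac12\bigl(|x-p_1|^{-1}+|x+p_1|^{-1}\bigr).
\]
This satisfies $\Delta v<0$, because $\Delta|x|^{-1}=-|x|^{-3}$. The function $|x|\,v$ tends to $1$ at infinity, and $|x\mp p_1|\,v$ tends to $1/2$ at $\pm p_1$. The convergence is in $C^2$ for the corresponding cylindrical metrics. So radial cut-offs far along the three ends make these functions constant there, while keeping $\Delta v<0$. Next,
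\[
\Delta\bigl(|y|^{-1}w(\log|y|)\bigr)=|y|^{-3}(w''-w).
\]
A slowly varying $w$ therefore changes the constant from $1/2$ to $1$ still closer to $\pm p_1$. Finally, put $u(x)=\epsilon^{-1}v(x/\epsilon)$ with $\epsilon$ small.
\end{proof}

Fix such data, with the balls close to the origin. The maps $\psi_\pm(x)=rx\pm p$ commute with $\varrho$, and carry the unit ball to $B_\pm$. For $Z=\mathcal D$ or $\mathcal P$, define a product
\[
m:Z\times Z\to Z .
\]
On $B_\pm$, the element $m(y_+,y_-)$ is $y_\pm$ transported by $\psi_\pm$. Elsewhere it is the identity if $Z=\mathcal D$, and $u^2dx^2$ if $Z=\mathcal P$. Let $y_0$ denote the base point $\mathrm{id}$ or $g_{\mathrm{tor}}$, and let $Z_0$ be its path component.

\begin{lem}\label{lem:unit}
The maps $m(\cdot,y_0)$ and $m(y_0,\cdot)$ are homotopic to the identity of $Z$.
\end{lem}

\begin{proof}
We treat the first map; the second is the same. For $\mathcal D$, move the centre of $B_+$ to the origin and then increase its radius to $1$.

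For $\mathcal P$, consider a closed ball $B'$ in the closed unit ball, with centre $p'$. Let $u'$ be a positive function on $\R^4\setminus\{p'\}$ with $\Delta u'<0$, equal to $|x|^{-1}$ on $\{|x|\geq1\}$ and to $|x-p'|^{-1}$ on $B'$. The pair $(B',u')$ defines a self-map of $\mathcal P$, which inserts a metric in $B'$ and uses $(u')^2dx^2$ outside. The map $m(\cdot,y_0)$ is of this form, with $B'=B_+$. For fixed $B'$ the allowed functions form a convex set.

Let $\zeta$ be a cut-off function equal to $1$ on $\{|x|\le1/3\}$ and to $0$ on $\{|x|\ge2/3\}$. Since $B_+$ is close to the origin, the function
\[
\zeta\,|x-\theta p|^{-1}+(1-\zeta)\,|x|^{-1}
\]
is allowed for the ball of radius $r$ about $\theta p$, for all $\theta\in[0,1]$. So we can deform our pair to a ball about the origin, with $u'=|x|^{-1}$. Increasing the radius to $1$ then gives the identity.
\end{proof}

Thus $Z_0$ is a connected $H$-space. In particular, for $j\ge1$ the group $\pi_j(Z_0)$ is abelian, it equals the set of free homotopy classes of maps $S^j\to Z_0$, and $m$ induces its addition.

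\subsection{Removing obstructions}
\hfill\break
An involution $\iota$ of $\R^4$ is \emph{admissible} if it equals $\varrho$ on $\{|x|\ge1\}$. It then acts on $\mathcal D$ and on $\mathcal P$ by
\[
\iota\cdot h=\iota\circ h\circ\varrho,\qquad \iota\cdot g=\iota_*g .
\]
The \emph{double} $\iota\natural\iota$ is the admissible involution equal to $\psi_\pm\circ\iota\circ\psi_\pm^{-1}$ on $B_\pm$ and to $\varrho$ elsewhere. By construction,
\begin{equation}\label{eq:equivariance}
(\iota\natural\iota)\cdot m(y,y')=m(\iota\cdot y,\ \iota\cdot y').
\end{equation}

We shall use repeatedly that a null-homotopic equivariant $j$-sphere extends to an equivariant $(j+1)$-sphere. One uses a null-homotopy on the upper hemisphere and its translate on the lower one.

\begin{lem}\label{lem:start}
For any admissible $\iota$, both $\mathcal D_0$ and $\mathcal P_0$ contain an equivariant $1$-sphere for $\iota\natural\iota$.
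\end{lem}

\begin{proof}
Let $f=\iota\varrho\in\mathcal D$, so that $\varrho f\varrho=f^{-1}$. Since $\varrho$ is joined to the identity by rotations, $f$ and $f^{-1}$ lie in the same component of $\mathcal D$. By Lemma~\ref{lem:unit}, the element
\[
(\iota\natural\iota)\cdot\mathrm{id}=m(f,f)=m(f,\mathrm{id})\circ m(\mathrm{id},f)
\]
lies in the component of $f^2$, which is $\mathcal D_0$. A path from $\mathrm{id}$ to this element, together with its translate, is an equivariant $1$-sphere. For $\mathcal P_0$, compose with the equivariant map $h\mapsto h_*g_{\mathrm{tor}}$.
\end{proof}

\begin{lem}\label{lem:step}
Let $Z$ be $\mathcal D$ or $\mathcal P$, and let $j\ge1$. Suppose that $Z_0$ contains an equivariant $j$-sphere for $\iota$.
\begin{enumerate}[leftmargin=*]
\item[(i)] $Z_0$ contains an equivariant $(j+1)$-sphere for $\iota\natural\iota$.
\item[(ii)] If multiplication by $2$ is bijective on $\pi_j(Z_0)$, then $Z_0$ contains an equivariant $(j+1)$-sphere for $\iota$ itself.
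\end{enumerate}
\end{lem}

\begin{proof}
Let $s$ be the given sphere. Its existence shows that $\iota$ preserves $Z_0$. Put $T=(-1)^{j+1}\iota_*$ on $\pi_j(Z_0)$. The antipodal map of $S^j$ has degree $(-1)^{j+1}$, so $T[s]=[s]$.

Given $\alpha\in\pi_j(Z_0)$, we can alter $s$ by $-\alpha$ on a small disc, and equivariantly on the antipodal disc. The new sphere has class $[s]-\alpha-T\alpha$. So an equivariant $(j+1)$-sphere exists as soon as $[s]$ lies in the image of $1+T$. For (ii), take $\alpha=[s]/2$.

For (i), put $s'(z)=m(s(z),s(z))$. It is equivariant for $\iota\natural\iota$ by \eqref{eq:equivariance}, and $[s']=2[s]$. Let $T'$ be the operator defined by $\iota\natural\iota$. Setting $y'=y_0$ in \eqref{eq:equivariance}, and using Lemma~\ref{lem:unit} and $\iota\cdot y_0\in Z_0$, we find that $T'=T$. Hence $[s']=(1+T')[s]$.
\end{proof}

\section{Homotopy Groups}\label{sec:main}
By Lemma~\ref{lem:standard} we may identify $\Sigma$ with $\R^4\cup\{\infty\}$, preserving orientations. The involution $\iota_\Sigma$ is linear in some chart about a fixed point. By the disc theorem, we can choose the identification so that $\iota_\Sigma$ becomes an admissible involution $\iota_0$. Define
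\[
\iota_{n+1}=\iota_n\natural\iota_n .
\]
On $S^4$, the involution $\iota_n$ is an equivariant connected sum of $2^n$ copies of $\iota_\Sigma$.

Let $X$ be $S^4$, or a connected sum of copies of $\overline{\CP}{}^2$, or a connected sum of copies of $S^2\times S^2$. Let $\iota_X$ be its standard involution from Example~\ref{ex:standard}, and put $c=\lceil b^+(X)/8\rceil$. Choose an oriented chart $\R^4\subset X$ in which $\iota_X=\varrho$; for $S^4$ we take the given one. Replacing $\varrho$ by $\iota_n$ in this chart gives an involution $\iota_{X,n}$ of the same smooth manifold $X$. It is balanced, and Theorem~\ref{thm:sum} and Proposition~\ref{prop:three} give
\[
|\deg(X,\iota_{X,n})|=3^{2^n}.
\]

\begin{lem}\label{lem:bound}
Let $n,k\ge1$. If $\Rp(X)$ contains an equivariant $k$-sphere for $\iota_{X,n}$, then
\[
\phi(k)\le n+4c+1 .
\]
\end{lem}

\begin{proof}
By Theorem~\ref{thm:congruence}, the number $2^{\phi(k)+1}$ divides one of $16^c(3^{2^n}\mp1)$. The $2$-adic valuation of $3^{2^n}-1$ is $n+2$, and that of $3^{2^n}+1$ is $1$.
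\end{proof}

\begin{thm}\label{thm:sphere}
For $k\ge1$, let $N(k)$ be the number of $j$ with $1\le j<k$ such that multiplication by $2$ is not bijective on $\pi_j(\Rp(S^4),g_{\mathrm{round}})$. Then
\[
N(k)\ge\phi(k)-2 .
\]
\end{thm}

\begin{proof}
By \eqref{eq:cap}, the groups in question are the $\pi_j(\mathcal P_0)$. Lemma~\ref{lem:start} gives an equivariant $1$-sphere in $\mathcal P_0$ for $\iota_1$. Apply Lemma~\ref{lem:step} for $j=1,\dots,k-1$, using (ii) when it is available and (i) otherwise. We obtain an equivariant $k$-sphere in $\mathcal P_0$ for $\iota_n$, with $n=1+N(k)$. The map \eqref{eq:cap} is equivariant, so Lemma~\ref{lem:bound} gives $\phi(k)\le N(k)+2$.
\end{proof}

\begin{thm}\label{thm:general}
Let $X$ and $c$ be as above. Let $\mathcal R\subset\Rp(X)$ be a subspace that is preserved by orientation-preserving diffeomorphisms and contains an $\iota_X$-invariant metric $g$. Then for every $k\ge1$ there is a $j$ with
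\[
k\le j\le 2k+8c+3\qquad\text{and}\qquad \pi_j(\mathcal R,g)\neq0 .
\]
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:start} and~\ref{lem:step}(i), there is an equivariant sphere $h:S^k\to\mathcal D_0$ for $\iota_k$. Extend each $h(z)$ to $X$ by the identity. Then
\[
\iota_{X,k}\circ h(z)=h(-z)\circ\iota_X .
\]
Since $g$ is $\iota_X$-invariant, $z\mapsto h(z)_*g$ is an equivariant $k$-sphere for $\iota_{X,k}$. It lies in the path component of $g$ in $\mathcal R$.

Put $K=2k+8c+4$. If $\pi_j(\mathcal R,g)=0$ for all $k\le j<K$, this sphere extends, one dimension at a time, to an equivariant $K$-sphere. Lemma~\ref{lem:bound} then gives $\phi(K)\le k+4c+1$. But $K$ is even, so $\phi(K)\ge K/2=k+4c+2$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The four-sphere}
\hfill\break
We have $\phi(4)=3$ and $\phi(8i)=4i$. So at least one of $\pi_1,\pi_2,\pi_3$ of $\Rp(S^4)$ is non-zero at the round metric, and so are at least $4i-2$ of the groups $\pi_1,\dots,\pi_{8i-1}$.

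\subsection{Sums of projective planes}
\hfill\break
The space $\Rp(X)$ does not depend on the orientation. So Theorem~\ref{thm:general} applies to $\Rp(\#_n\CP^2)$ with $c=0$, and gives a non-zero homotopy group in every range of degrees $[k,2k+3]$.

Moreover, $\Rp(\#_n\CP^2)$ is either disconnected or has non-trivial fundamental group. Otherwise it would contain an equivariant $2$-sphere for every involution, including $\iota_{X,0}$. Theorem~\ref{thm:congruence} would then give $3\equiv\pm1\pmod 8$.

\subsection{Stronger curvature conditions}
\hfill\break
The round, Fubini-Study and product metrics are invariant under the standard involutions of $S^4$, $\CP^2$ and $S^2\times S^2$. In Theorem~\ref{thm:general} we may therefore take $\mathcal R$ to be the space of positive Ricci curvature metrics on any of the three, or the space of positive sectional curvature metrics on either of the first two. Each of these spaces has infinitely many non-zero homotopy groups.

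\end{document}
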